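\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Sharp Convergence Rates for Dirichlet Eigenvalues\\ in Stochastic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rate of convergence of the Dirichlet eigenvalues, uniformly in the index,
for elliptic operators with rapidly oscillating random coefficients in smooth domains of
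dimension $d\ge 3$. The error in an eigenvalue of size $\lambda$ is at most
$C(\e\lambda+\e^2\lambda^2)$, in place of the known rate $\e\lambda^{3/2}$.
We identify the first term with a boundary layer energy and the second with dispersion.
For a natural class of media the bound is attained by every eigenvalue below $c/\e$, with a positive
error, and by every eigenvalue between $C/\e$ and $c/\e^2$, with a negative error.
If $d=3$, a logarithmic neighborhood of $\lambda=1/\e$ is excluded from these statements;
there the upper bound holds with a logarithmic loss.
\end{abstract}

\section{Introduction}

Let $\lambda_{\e,k}$ be the $k$th Dirichlet eigenvalue of $\cL_\e=-\dv[A(x/\e)\nabla]$ in a bounded
domain $\Omega\subset\R^d$, and let $\lambda_k$ be the $k$th eigenvalue of the homogenized operator.
An $L^2$ convergence rate for solutions gives a rate for $\lambda_{\e,k}-\lambda_k$
(see \cite{JKO,KLS1}). The best bounds known to hold uniformly in $k$ have the form
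\begin{equation}\label{old}
|\lambda_{\e,k}-\lambda_k|\le C\e\lambda_k^{3/2}.
\end{equation}
Our aim is to find the true size of $\lambda_{\e,k}-\lambda_k$, for all $k$ at once, when $A$ is random
and $d\ge3$. It turns out to be $\e\lambda_k+(\e\lambda_k)^2$, which is of smaller order than
(\ref{old}) in the whole range $1\ll\lambda_k\ll\e^{-2}$. We also compute both terms and determine their signs.

We work with a real symmetric random matrix field $A(y)$ on $\R^d$, $d\ge 3$, such that
\begin{equation}\label{ell}
\mu|\xi|^2\le A(y)\xi\cdot\xi\le\mu^{-1}|\xi|^2\qquad\text{for } y,\xi\in\R^d,
\end{equation}
where $\mu>0$, and
\begin{equation}\label{stat}
A(\cdot+y)\text{ has the same law as }A\text{ for every }y\in\R^d.
\end{equation}
The field is assumed to be locally generated. This means that there are independent random variables $Z_z$,
indexed by a lattice in $\R^d$ and taking values in a Polish space, and a number $r_0$, such that for every open set $U$,
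\begin{equation}\label{local}
A|_U\text{ is a measurable function of }\{Z_z:\ \operatorname{dist}(z,U)<r_0\}.
\end{equation}
Local functions of a Poisson process or of white noise are examples. No smoothness of $A$ is required.
After a linear change of variables we may assume that the homogenized matrix is the identity.
Then $\lambda_k$ are the Dirichlet eigenvalues of $-\Delta$, with orthonormal eigenfunctions $\varphi_k$.
We write $\chi_\xi$ for the stationary corrector in the direction $\xi$, and
\[
q_\xi=A(\xi+\nabla\chi_\xi),\qquad B_\xi=q_\xi\cdot(\xi+\nabla\chi_\xi)
\]
for its flux and its energy density.

Set $\ell=|\ln\e|$ and $N=6d+10$. We call the index $k$ \emph{exceptional} if
\[
d=3\quad\text{and}\quad \ell^{-N}\le\e\lambda_k\le\ell^{N}.
\]
Thus no index is exceptional when $d\ge4$. An event holds \emph{with overwhelming probability} if, for every $M$,
its probability is at least $1-\e^M$ for all sufficiently small $\e$.
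In the next three theorems $\Omega$ is a bounded $C^\infty$ domain and $A$ satisfies (\ref{ell})--(\ref{local}).

\begin{thm}\label{main-rate}{\rm (Convergence rate)}
With overwhelming probability,
\begin{equation}\label{rate}
|\lambda_{\e,k}-\lambda_k|\le C\big\{\e\lambda_k+(\e\lambda_k)^2\big\}
\end{equation}
for all nonexceptional $k\ge1$, and {\rm(\ref{rate})} holds with $C\ell^N$ in place of $C$ for all exceptional $k$.
\end{thm}

\begin{thm}\label{main-sign}{\rm (Sharpness and sign)}
Each of the following holds with overwhelming probability.

{\rm (i)} If $A(-\,\cdot)$ has the same law as $A$, and $\chi_\xi\neq0$ for all $\xi\ne0$, then
\[
\lambda_{\e,k}-\lambda_k\ge c\,\e\lambda_k\quad\text{for all nonexceptional $k$ with }\lambda_k\le c\,\e^{-1}.
\]

{\rm (ii)} If $B_\xi$ is nonconstant for all $\xi\neq0$, then
\[
\lambda_{\e,k}-\lambda_k\le -c\,(\e\lambda_k)^2\quad\text{for all nonexceptional $k$ with }C\e^{-1}\le\lambda_k\le c\,\e^{-2}.
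\]
\end{thm}

Both hypotheses hold for a two-phase medium with Poisson distributed spherical inclusions (Remark \ref{poisson}).

Theorems \ref{main-rate}--\ref{main-sign} come from an expansion. In Section 3 we define a continuous function $b$ on
$\mathbb{S}^{d-1}$ and a nonnegative quartic form $D(\xi)=D_{ijlm}\xi_i\xi_j\xi_l\xi_m$, with $D_{ijlm}$ totally symmetric.
They depend only on the law of $A$. Let $n$ be the outward unit normal and
\begin{equation}\label{P}
P_\e(u)=\e\int_{\partial\Omega}b(n)|\partial_nu|^2\,d\sigma-\e^2\int_\Omega D_{ijlm}\,\partial_{ij}u\,\partial_{lm}u\,dx .
\end{equation}
Let $\Lambda_{\e,k}$ be the $k$th eigenvalue, relative to the $L^2$ norm, of the deterministic form
$\int_\Omega|\nabla u|^2+P_\e(u)$ on the span of $\{\varphi_j:\lambda_j\le2\lambda_k\}$.

\begin{thm}\label{main-exp}{\rm (Two-term expansion)}
Let $\theta>0$. With overwhelming probability,
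\[
|\lambda_{\e,k}-\Lambda_{\e,k}|\le\theta\big\{\e\lambda_k+(\e\lambda_k)^2\big\}
\]
for all nonexceptional $k$ with $\e^2\lambda_k\le\ell^{-N}$.
\end{thm}

If the law of $A$ is invariant under $O(d)$, then $b\equiv b_0$ and $D(\xi)=D_0|\xi|^4$ with $b_0,D_0\ge0$,
and the expansion becomes explicit.

\begin{cor}\label{main-cor}
Suppose that the law of $A$ is invariant under $O(d)$. For every $\theta>0$ there is $s_0>0$ such that,
with overwhelming probability,
\[
\big|\lambda_{\e,k}-\lambda_k+D_0(\e\lambda_k)^2\big|\le C\e\lambda_k+\theta(\e\lambda_k)^2
\]
for all nonexceptional $k$ with $\e^2\lambda_k\le s_0^2$. If $\Omega$ is a ball of radius $R$, then for the same $k$,
\[
\Big|\lambda_{\e,k}-\lambda_k-\frac{2b_0}{R}\,\e\lambda_k+D_0(\e\lambda_k)^2\Big|\le\theta\big\{\e\lambda_k+(\e\lambda_k)^2\big\}.
\]
Moreover, with $c_d=(2\pi)^{-d}|B(0,1)|$, the integrated density of states of $\cL_1$ satisfies
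\begin{equation}\label{ids}
\mathcal N(E)=c_dE^{d/2}\Big\{1+\frac d2D_0E+o(E)\Big\}\qquad\text{as }E\to0 .
\end{equation}
\end{cor}

We do not know whether exceptional indices really behave differently.
We do not treat $d=2$, systems, or Lipschitz domains, and conditions (\ref{stat})--(\ref{local}) exclude
nonconstant periodic coefficients.

Let us review what was known. For periodic coefficients, Kenig, Lin and Shen \cite{KLS1} deduced from their $L^2$
estimates that the eigenvalue error is at most $C_k\,\e$ in $C^{1,1}$ domains, with a logarithmic loss in Lipschitz domains.
In \cite{KLS2} they proved (\ref{old}). First-order corrections for a fixed eigenvalue were studied in
\cite{MV,Zhuge}, and expansions for a growing range of $k$ were obtained in one dimension in \cite{CZ}.
For random coefficients, Duerinckx \cite{Du} obtained the rate and the Gaussian fluctuations of a fixed eigenvalue;
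see \cite{BFJR} for estimates of the boundary layer. Armstrong and Venkatraman \cite{AV} proved (\ref{old}) for the graph Laplacian on a Poisson
point cloud, $d\ge3$, and they describe the power $3/2$ as sharp. Theorem \ref{main-rate} shows that it is not sharp for the
operators considered here. The form $-D$ is the Burnett coefficient. Its sign was found in the periodic case in \cite{COV},
whose computation we adapt; see \cite{BG} for dispersion of waves in random media in $\R^d$.

We next outline the proof. At frequency $\omega=\sqrt{\lambda_k}$ the resolvents of $\cL_\e$ and $-\Delta$ differ by
the relative amount $\e\omega$, because of the corrector. So no estimate in operator norm can improve (\ref{old}).
We measure errors instead in the quadratic form
\[
G(u)=\sum_j\big(|\lambda_j-\lambda|+\gamma\lambda\big)\langle u,\varphi_j\rangle^2,
\]
where $\lambda$ is the spectral parameter and $\gamma$ is the desired relative accuracy.
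An error bounded by $\theta G$ moves an eigenvalue near $\lambda$ by only $O(\theta\gamma\lambda)$.
Given $u$ of frequency $O(\omega)$, we let $w$ solve $(\cL_\e+\lambda)w=(-\Delta+\lambda)u$ and study
$\int_\Omega A(x/\e)\nabla w\cdot\nabla w-\lambda\int_\Omega w^2$ as a random quadratic form in $u$.
Its mean is computed in Section 5, with the help of the Rellich estimates of Section 4.
Its fluctuation is bounded in Section 6 by combining a matrix Efron--Stein inequality, the large-scale Lipschitz estimate, and
Sogge's bound for spectral clusters. In Section 7 we pass from this form to the eigenvalues.
Section 8 covers the range $\e^2\lambda_k\ge\ell^{-N}$ by comparing two different values of $\e$.

Resampling the coefficients is a standard device in stochastic homogenization \cite{GO1}.
The principle that a random perturbation is small on a thin spectral shell, and the use of matrix concentration to exploit it,
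come from work on weakly random Schr\"odinger operators \cite{SSW,BDH}.

Repeated coordinate indices are summed. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Omega)$, and
$\delta(x)=\operatorname{dist}(x,\partial\Omega)$. The positive constants $C$ and $c$ depend only on $\Omega$ and on the model (\ref{ell})--(\ref{local}).

\section{Correctors and uniform regularity estimates}

This section fixes the notation for stationary fields and states the four results that we quote.

Let $\cH$ be the space of real, square integrable functions of $A$. The translations act on $\cH$ as a strongly continuous orthogonal
group with generators $\partial_1,\dots,\partial_d$. Let $\cH^1$ be the intersection of their domains.
We identify an element of $\cH$ with the stationary field it generates. By (\ref{local}) the group is mixing, so
an element that is invariant under the translations along one line is constant.

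For a matrix field $S$ put $(\dv S)_i=\partial_jS_{ij}$. If $S$ is skew-symmetric, $\dv S$ is divergence free.
We use two standard consequences of ergodicity and the spectral theorem (cf.\ \cite[Chapter 7]{JKO}).
Every $g\in\cH$ with mean zero is a limit of fields $\dv h$ with $h\in(\cH^1)^d$.
Every $F\in\cH^d$ with mean zero that is orthogonal to $\nabla\cH^1$ is a limit of fields $\dv\Sigma$, with $\Sigma$ skew-symmetric and with entries in $\cH^1$.

\begin{thm}\label{corr}
There exist $\chi_\xi\in\cH^1$ and skew-symmetric $S_\xi$ with entries in $\cH^1$, linear in $\xi$ and of mean zero, such that
$q_\xi=\xi+\dv S_\xi$. Moreover, for every $p<\infty$,
\begin{equation}\label{mom}
\E\big[(1+|\chi_\xi|)^p(1+|\nabla\chi_\xi|^2)\big]<\infty .
\end{equation}
\end{thm}

\begin{proof}
The field $A$ has a finite range of dependence and $d\ge3$. The existence of the stationary correctors, and the finiteness of all moments of
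$\|\chi_\xi\|_{L^2(B(0,2))}$, are proved in \cite[Theorem 4.1 and Section 6.1]{AKM} and \cite[Corollary 2]{GO2}.
By the estimates of De Giorgi and Caccioppoli, $\|\chi_\xi\|_{L^\infty(B(0,1))}$ and $\|\nabla\chi_\xi\|_{L^2(B(0,1))}$ also have all moments.
This gives (\ref{mom}) by stationarity.
\end{proof}

We write $\chi_i,q_i,S_i$ when $\xi=e_i$. Put $\Omega(x,r)=\Omega\cap B(x,r)$.

\begin{thm}\label{lip}
Let $x\in\overline\Omega$ and $\e\le r\le R$. Outside an event of probability at most $Ce^{-cr/\e}$, every solution of
$\cL_\e v=0$ in $\Omega(x,R)$ with $v=0$ on $\partial\Omega\cap B(x,R)$ satisfies
\[
r^{-d}\int_{\Omega(x,r)}|\nabla v|^2\le CR^{-d}\int_{\Omega(x,R)}|\nabla v|^2 .
\]
\end{thm}

This large-scale Lipschitz estimate originates in \cite{AS}. The form above follows by applying \cite[Theorem 3.3]{AKM} at $x$, and the
rescaled boundary estimate of \cite[Section 3.5]{AKM} at a nearest boundary point.

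\begin{thm}\label{sogge}{\rm (\cite[Theorem 1.1]{So})}
For $x\in\Omega$ and $s\ge0$,
\[
\sum_{s\le\sqrt{\lambda_j}<s+1}\varphi_j(x)^2\le C(1+s)^{d-1}.
\]
\end{thm}

\begin{thm}\label{es}{\rm (\cite[Theorem 4.2]{PMT})}
Let $X$ be a bounded, centered, symmetric $\nu\times\nu$ matrix function of finitely many independent variables $Z=(Z_z)$.
Let $X^z$ be obtained by replacing $Z_z$ with an independent copy, and let $Y=\frac12\sum_z\E[(X-X^z)^2\,|\,Z]$. Then for every integer $p\ge1$,
\[
\E\|X\|_{\rm op}^{2p}\le\nu\,(4p)^p\,\E\|Y\|_{\rm op}^p .
\]
\end{thm}

The statement in \cite{PMT} is for Schatten norms and implies this one.

\section{The coefficients $D$ and $b$}

For $\xi\in\R^d$ we define
\begin{equation}\label{defD}
D(\xi)=\sup\big\{2\E[B_\xi\, g]-\E[A\nabla g\cdot\nabla g]:\ g\in\cH^1\cap L^\infty,\ \E g=0\big\}.
\end{equation}
Clearly $D(\xi)\ge0$, with equality if and only if $B_\xi$ is constant. For $\psi\in\cH^1$ with mean zero, let
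\begin{equation}\label{defF}
\mathcal F_\xi(\psi)=\E\big[A(\chi_\xi\xi+\nabla\psi)\cdot(\chi_\xi\xi+\nabla\psi)\big]-2\E[\psi\,\xi\cdot q_\xi]-|\xi|^2\E[\chi_\xi^2].
\end{equation}

\begin{lemma}\label{bulk}
The function $D$ is a quartic form. There are constant vectors $c_{ij}$ with $(c_{ij}\cdot\xi)\xi_i\xi_j\equiv0$ for which the following holds.
Given $\theta>0$, there exist $\psi_{ij}=\psi_{ji}\in\cH^1$ of mean zero and skew-symmetric matrices $\Sigma_{ij}$ with entries in $\cH^1$ such that,
with $H_{ij}=\frac12(\chi_ie_j+\chi_je_i)+\nabla\psi_{ij}$,
\begin{gather}
\big\|AH_{ij}-\tfrac12(S_ie_j+S_je_i)-c_{ij}-\dv\Sigma_{ij}\big\|_{\cH}\le\theta,\label{bulk1}\\
\big|\mathcal F_\xi(\psi_{ij}\xi_i\xi_j)+D(\xi)\big|\le\theta|\xi|^4.\label{bulk2}
\end{gather}
\end{lemma}

\begin{proof}
We drop the subscript $\xi$. Take $\psi=\frac12(\chi^2-\E\chi^2)+g$, with $g$ as in (\ref{defD}). Then
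$\chi\xi+\nabla\psi=\chi(\xi+\nabla\chi)+\nabla g$, and therefore
\[
\mathcal F(\psi)=\E[\chi^2(B-\xi\cdot q)]+2\E[\chi\,q\cdot\nabla g]-2\E[g\,\xi\cdot q]+\E[A\nabla g\cdot\nabla g].
\]
Since $q$ is orthogonal to gradients, $\E[q\cdot\nabla(\chi^3)]=\E[q\cdot\nabla(\chi g)]=0$. Both identities are justified by truncating $\chi$ and using (\ref{mom}).
As $B-\xi\cdot q=q\cdot\nabla\chi$, we get $\mathcal F(\psi)=\E[A\nabla g\cdot\nabla g]-2\E[Bg]$.
Such $\psi$ are dense among the elements of $\cH^1$ with mean zero. Hence $\inf\mathcal F_\xi=-D(\xi)$.

Next, $q=\xi+\dv S$ gives
\begin{equation}\label{ibp}
\E[\psi\,\xi\cdot q]=\E[S\xi\cdot\nabla\psi]\qquad\text{if }\E\psi=0 .
\end{equation}
Thus $\mathcal F$ is a coercive quadratic functional of $\nabla\psi$. Its minimizer $\Pi_\xi$ in the closure of $\nabla\cH^1$ is characterized by the condition that
\[
F_\xi=A(\chi\xi+\Pi_\xi)-S\xi
\]
is orthogonal to gradients. So $\Pi_\xi=\Pi_{ij}\xi_i\xi_j$ and $F_\xi=F_{ij}\xi_i\xi_j$, with coefficients symmetric in $i,j$, and $D$ is a quartic form.
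By (\ref{ibp}) with $\psi=\chi$,
\[
\E[F_\xi]\cdot\xi=\E[F_\xi\cdot(\xi+\nabla\chi)]=\E[\chi\,\xi\cdot q]-\E[S\xi\cdot\nabla\chi]=0 .
\]
It remains to set $c_{ij}=\E F_{ij}$ and to approximate $\Pi_{ij}$ by $\nabla\psi_{ij}$ and $F_{ij}-c_{ij}$ by $\dv\Sigma_{ij}$.
\end{proof}

We turn to the boundary layer. Let $\cT$ be the span of the products $\eta(t)g$ with $\eta\in C_c^\infty([0,\infty))$ and $g\in\cH^1$,
and let $\cT_0=\{\zeta\in\cT:\zeta(0)=0\}$. The variable $t$ is the depth below the boundary.
For $n\in\mathbb{S}^{d-1}$ put $\nabla^n=\nabla-n\,\partial_t$, and let $\dv^n$ be the corresponding divergence. Define
\begin{equation}\label{defb}
\begin{gathered}
\beta(n)=\inf\Big\{\int_0^\infty\E[A\nabla^n\zeta\cdot\nabla^n\zeta]\,dt:\ \zeta\in\cT,\ \zeta(0)=-\chi_n\Big\},\\
\tau(n)=\E[\chi_n\,n\cdot q_n],\qquad b(n)=\beta(n)-\tau(n).
\end{gathered}
\end{equation}

\begin{lemma}\label{half}
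The function $\beta$ is continuous, and $\beta(n)>0$ if $\chi_n\ne0$.
Given $\theta\in(0,1)$, there exist a function $\zeta$ and a skew-symmetric matrix $\Theta$, whose entries are finite sums of elements of $\cT$ multiplied
by smooth functions of $n$, such that for every $n$ we have $\zeta|_{t=0}=-\chi_n$ and
\begin{equation}\label{half1}
\int_0^\infty\E|A\nabla^n\zeta-\dv^n\Theta|^2dt\le\theta^2,\qquad
\Big|\int_0^\infty\E[A\nabla^n\zeta\cdot\nabla^n\zeta]\,dt-\beta(n)\Big|\le C\theta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $n$ and let $\mathbb H=L^2((0,\infty);\cH^d)$. For $\zeta\in\cT$ and skew-symmetric $\Theta$ with entries in $\cT$, integration by parts gives
\begin{equation}\label{green}
\int_0^\infty\E[\nabla^n\zeta\cdot\dv^n\Theta]\,dt=\E[\nabla\zeta(0)\cdot\Theta(0)n].
\end{equation}
So the subspaces $\nabla^n\cT_0$ and $\{\dv^n\Theta\}$ of $\mathbb H$ are orthogonal. We claim that their sum is dense.

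Let $F$ be orthogonal to both. We may apply to $F$ the spectral projection of $-\partial_j\partial_j$ onto a bounded interval,
and so assume that the $\partial_j$ act as bounded operators. Write $F=F_nn+F'$ and $\nabla=n\partial_n+\nabla'$, where the primed vectors are orthogonal to $n$.
We test $F$ against $\nabla^n\cT_0$ and against $\dv^n\Theta$ with $\Theta=g\,(e\otimes n-n\otimes e)$, $g\in\cT$, $e\perp n$. This yields
\[
\partial_tF_n=\partial_nF_n+\nabla'\cdot F',\qquad\partial_tF'=\partial_nF'-\nabla'F_n,\qquad F'(0)=0 .
\]
It follows that $\E[F_n^2-|F'|^2]$ does not depend on $t$. Being integrable in $t$, it vanishes. Hence $F(0)=0$, and $F=0$ by uniqueness
for this linear ordinary differential equation. The claim is proved.

Let $\Gamma$ minimize the energy in (\ref{defb}) over the closure in $\mathbb H$ of the admissible gradients.
Then $A\Gamma$ is orthogonal to $\nabla^n\cT_0$, so it is a limit of fields $\dv^n\Theta$.
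Fix $\eta\in C_c^\infty([0,\infty))$ with $\eta(0)=1$. We obtain $y\in\cT_0$ and $\Theta$ such that $\zeta=y-\eta\chi_n$ satisfies
$\|A\nabla^n\zeta-\dv^n\Theta\|_{\mathbb H}<\theta$. With the same $y$ and $\Theta$, this inequality persists for nearby $n$.
It is also convex in $(y,\Theta)$. A partition of unity on the sphere therefore gives the first estimate in (\ref{half1}) for all $n$.

The field $\nabla^n\zeta-\Gamma$ is orthogonal to both $A\Gamma$ and $\dv^n\Theta$. Hence the first estimate implies
$\|\nabla^n\zeta-\Gamma\|_{\mathbb H}\le C\theta$, and the second follows. In particular, $\beta$ is a uniform limit of continuous functions.

Finally, if $\beta(n)=0$, then (\ref{green}) shows that $\nabla'\chi_n=0$. By mixing, $\chi_n=0$.
\end{proof}

\begin{remark}\label{poisson}
The corrector and the flux of $A(-y)$ are $-\chi_\xi(-y)$ and $q_\xi(-y)$. So $\tau=0$ if the law of $A$ is invariant under this reflection.
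Hence the hypothesis of Theorem \ref{main-sign}(i) gives $b\ge c$. The hypothesis of (ii) gives $D(\xi)\ge c|\xi|^4$.

Suppose that $A=a_1I$ on the union of the unit balls centered at the points of a Poisson process, and $A=a_2I$ elsewhere, with $a_1\ne a_2$.
Then $\dv(A\xi)\ne0$, so $\chi_\xi\ne0$. Suppose that $B_\xi$ were constant, and hence positive. Consider an isolated ball, which exists almost surely.
Near its surface, the function $y\cdot\xi+\chi_\xi$ is harmonic on each side and has a gradient of constant length. So it is affine on each side.
By continuity the two affine functions agree, and continuity of the flux forces their gradient to vanish. This contradicts $B_\xi>0$.
\end{remark}

\section{Estimates for spectral clusters}

The following notation is in force in Sections 4--7. Fix a small $\theta>0$. Let $k$ satisfy $\e^2\lambda_k\le\ell^{-N}$, and set
\begin{equation}\label{gamma}
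\omega=\sqrt{\lambda_k},\qquad\gamma=\e+\e^2\omega^2+\ell^{N/4}\e^{d/2}\omega^{(d-1)/2}.
\end{equation}
Let $\lambda\in[\frac12\lambda_k,\frac32\lambda_k]$ be deterministic, and let $\cV$ be the span of $\{\varphi_j:\lambda_j\le\lambda_k/\theta\}$.
For $u=\sum u_j\varphi_j\in\cV$ put $f=(-\Delta+\lambda)u$ and
\begin{gather*}
G_0(u)=\sum_j|\lambda_j-\lambda|u_j^2,\qquad G(u)=G_0(u)+\gamma\lambda\|u\|^2,\\
\cE(u)=\e\int_{\partial\Omega}|\partial_nu|^2+\e^2\|f\|^2 .
\end{gather*}
We also write $\|v\|_\lambda^2=\|\nabla v\|^2+\lambda\|v\|^2$.

Constants $C$ are independent of $\theta$, while $C_\theta$ may depend on it. By $o(1)$ we mean a quantity that tends to zero with $\e$ for fixed $\theta$,
uniformly in $k$, $\lambda$ and $u$. For example, $\gamma=o(1)$ and $C_\theta\,\e\omega\ell=o(1)$. We always take $\e$ small, depending on $\theta$.

\begin{lemma}\label{cluster}
For $u\in\cV$,
\begin{align}
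&\e\int_{\partial\Omega}|\partial_nu|^2\le C\e\lambda\|u\|^2+o(1)G_0(u),\label{c1}\\
&\Big|\e\int_{\partial\Omega}(x\cdot n)|\partial_nu|^2-2\e\lambda\|u\|^2\Big|\le C\theta\e\lambda\|u\|^2+o(1)G_0(u),\label{c2}\\
&\cE(u)\le C\{\e\lambda+(\e\lambda)^2\}\|u\|^2+o(1)G_0(u)\le CG(u),\label{c3}\\
&\|f\|_{L^\infty(\Omega)}^2\le C_\theta\,\lambda\,(\gamma^{-1}\omega^{d-1}+\ell\,\omega^d)\,G(u).\label{c4}
\end{align}
\end{lemma}

\begin{proof}
As in \cite{HT,BH}, we start from the Rellich identity. For a smooth vector field $h$,
\[
\int_{\partial\Omega}(h\cdot n)|\partial_nu|^2=\int_\Omega\Big\{2(\Delta u+\lambda u)\,h\cdot\nabla u+2\partial_ih_j\,\partial_iu\,\partial_ju-(|\nabla u|^2-\lambda u^2)\dv h\Big\}.
\]
Write $u=u^{(0)}+u'$ with $u'=\sum_{m\ge1}u^{(m)}$. Here $u^{(0)}$ contains the modes with $|\lambda_j-\lambda|\le\theta\omega$, and $u^{(m)}$ those with
$2^{m-1}\theta\omega<|\lambda_j-\lambda|\le2^m\theta\omega$. There are at most $C_\theta\ell$ nonzero pieces. Choosing $h=n$ on $\partial\Omega$, we find
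\[
\int_{\partial\Omega}|\partial_nu^{(0)}|^2\le C\lambda\|u^{(0)}\|^2,\qquad
\int_{\partial\Omega}|\partial_nu^{(m)}|^2\le C_\theta2^m\lambda\|u^{(m)}\|^2\le C_\theta\,\omega\, G_0(u^{(m)}).
\]
By the Cauchy inequality,
\[
\e\int_{\partial\Omega}|\partial_nu'|^2+\e\lambda\|u'\|^2\le C_\theta\,\e\omega\ell\,G_0(u)=o(1)G_0(u).
\]
This proves (\ref{c1}). For $h=x$ the identity gives $\int_{\partial\Omega}(x\cdot n)|\partial_nu^{(0)}|^2=(2+O(\theta))\lambda\|u^{(0)}\|^2$, and (\ref{c2}) follows.
Estimate (\ref{c3}) is a consequence of (\ref{c1}) and of $(\lambda_j+\lambda)^2\le8\lambda^2+C_\theta\lambda|\lambda_j-\lambda|$. Finally,
\[
|f(x)|^2\le C_\theta\lambda^2\,G(u)\sum_{\lambda_j\le\lambda_k/\theta}\frac{\varphi_j(x)^2}{|\lambda_j-\lambda|+\gamma\lambda}.
\]
We group the frequencies $\sqrt{\lambda_j}$ into unit intervals and apply Theorem \ref{sogge}. The intervals within distance $2$ of $\sqrt\lambda$ contribute at most
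$C\omega^{d-1}/(\gamma\lambda)$ to the sum, and the others at most $C_\theta\ell\,\omega^{d-2}$. This proves (\ref{c4}).
\end{proof}

Near $\partial\Omega$ let $n(x)=-\nabla\delta(x)$, and let $u_n(x)$ be the value of $\partial_nu$ at the boundary point nearest to $x$.

\begin{lemma}\label{layer}
Let $u\in\cV$ and $\Omega_*=\{x\in\Omega:\delta(x)<t_0\e\}$, where $1\le t_0\le C_\theta$. Then
\begin{align}
&\e^2\|\nabla^2u\|^2+\e^2\lambda\|\nabla u\|^2\le C\cE(u),\qquad\e^4\|\nabla^3u\|^2=o(1)\cE(u),\label{l0}\\
&\int_{\Omega_*}\big\{|\nabla u-u_nn|^2+\e^2|\nabla^2u|^2\big\}=o(1)\cE(u),\label{l1}\\
&\int_{\Omega_*}\big\{|\nabla u|^2+(t_0\e)^{-2}u^2\big\}\le Ct_0\,\e\int_{\partial\Omega}|\partial_nu|^2+o(1)\cE(u),\label{l2}\\
&\e^2\int_\Omega\partial_{ij}u\,\partial_{lm}u=-\e^2\int_\Omega\partial_mu\,\partial_{ijl}u+o(1)\cE(u).\label{l3}
\end{align}
In particular, the left side of {\rm(\ref{l3})} is totally symmetric in $i,j,l,m$ up to $o(1)\cE(u)$.
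\end{lemma}

\begin{proof}
Elliptic regularity gives $\|u\|_{H^2}\le C\|f\|$ and $\|u\|_{H^3}\le C\|\nabla\Delta u\|\le C_\theta\,\omega\|f\|$. This implies (\ref{l0}).
By the trace inequality, uniformly for small $s\ge0$,
\[
\e^3\int_{\{\delta=s\}}|\nabla^2u|^2\le C\e^3\|u\|_{H^2}\|u\|_{H^3}=o(1)\cE(u).
\]
Integration along the normals gives (\ref{l1}) and then (\ref{l2}). The boundary term omitted in (\ref{l3}) is at most
$\e^2\int_{\partial\Omega}|\nabla u||\nabla^2u|=o(1)\cE(u)$.
\end{proof}

\section{The resolvent, part I: the mean}

Let $T=(\cL_\e+\lambda)^{-1}$, with the Dirichlet condition, and for $v\in H^1_0(\Omega)$ let
\[
Q(v)=\int_\Omega A(x/\e)\nabla v\cdot\nabla v-\lambda\int_\Omega v^2 .
\]
We use the same letter for a quadratic form and for its symmetric bilinear form.

\begin{thm}\label{mean}
Let $u\in\cV$ and $w=Tf$. Then $\lambda\,\E\|w-u\|^2\le CG(u)$ and
\[
\big|\E\,Q(w)-\langle(-\Delta-\lambda)u,u\rangle-P_\e(u)\big|\le C\theta\,G(u).
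\]
\end{thm}

We first construct an approximation of $w$. Take $\psi_{ij},\Sigma_{ij},\zeta,\Theta$ from Lemmas \ref{bulk} and \ref{half}, and take
$h_j\in(\cH^1)^d$ with $\|\chi_j-\dv h_j\|_\cH\le\theta$. Fix $\eta\in C_c^\infty([0,1))$ equal to $1$ near $0$. Choose $t_0\ge 1$ so that $\zeta$ and $\Theta$ vanish for $t\ge t_0$.
From now on stationary fields, including $A$ and $\nabla\chi_i$, are evaluated at $x/\e$, and we substitute $t=\delta(x)/\e$ and $n=n(x)$. Set
\begin{align*}
V&=u+\e\chi_i\,\partial_iu+\e^2\psi_{ij}\,\partial_{ij}u,\\
W&=\e\,\zeta\,(n\cdot\nabla u)-\eta\,\big\{\e\chi_i\big(\partial_iu-n_i\,(n\cdot\nabla u)\big)+\e^2\psi_{ij}\,\partial_{ij}u\big\}.
\end{align*}
Then $W$ vanishes outside $\Omega_*$, and $v=V+W$ belongs to $H_0^1(\Omega)$. Also,
\begin{equation}\label{gradV}
\nabla V=(e_i+\nabla\chi_i)\,\partial_iu+\e H_{ij}\,\partial_{ij}u+\e^2\psi_{ij}\nabla\partial_{ij}u .
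\end{equation}
Write $F_1\simeq F_2$ if $\E\int_{\Omega_*}|F_1-F_2|^2=o(1)\cE(u)$. Since $u$ is deterministic and all the stationary fields above are square integrable,
(\ref{l0})--(\ref{l2}) give
\begin{equation}\label{inlayer}
\nabla V\simeq(n+n_i\nabla\chi_i)u_n,\quad\nabla W\simeq(\nabla^n\zeta)u_n,\quad\dv\big(\e\,\Theta\,(n\cdot\nabla u)\big)\simeq(\dv^n\Theta)u_n .
\end{equation}
In the same way $\E\|W\|^2\le C_\theta\e^2\cE(u)$, and
\begin{equation}\label{mass}
\lambda\,\E\|v-u-\e\chi_i\partial_iu\|^2=o(1)\cE(u).
\end{equation}
Integrals over $\Omega_*$ are computed in normal coordinates. For a function $F$ with $|F|\le C_\theta$,
\begin{equation}\label{coarea}
\int_{\Omega_*}F(n,\delta/\e)\,u_n^2\,dx=\e\int_{\partial\Omega}\Big(\int_0^{t_0}F(n,t)\,dt\Big)|\partial_nu|^2\,d\sigma+o(1)\cE(u).
\end{equation}

\begin{lemma}\label{approx}
We have $\E\|w-v\|_\lambda^2\le C\theta^2\cE(u)$.
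\end{lemma}

\begin{proof}
For $\phi\in H^1_0(\Omega)$,
\begin{equation}\label{weak}
\int_\Omega\big\{A\nabla(v-w)\cdot\nabla\phi+\lambda(v-w)\phi\big\}=\int_\Omega(A\nabla v-\nabla u)\cdot\nabla\phi+\lambda\int_\Omega(v-u)\phi .
\end{equation}
By Theorem \ref{corr}, $q_i\partial_iu=\nabla u+\dv(\e S_i\partial_iu)-\e S_ie_j\,\partial_{ij}u$. We combine this with (\ref{gradV}) and (\ref{bulk1}) for $V$,
and we use (\ref{inlayer}), (\ref{coarea}) and (\ref{half1}) for $W$. The result is
\[
A\nabla v-\nabla u=\dv\big(\e S_i\,\partial_iu+\e^2\Sigma_{ij}\,\partial_{ij}u+\e\,\Theta\,(n\cdot\nabla u)\big)+\e c_{ij}\,\partial_{ij}u+\rho,
\]
where $\E\|\rho\|^2\le(C\theta^2+o(1))\cE(u)$. The first term on the right is divergence free by skew-symmetry. So is the second, since $(c_{ij}\cdot\xi)\xi_i\xi_j\equiv0$.
Thus only $\rho$ contributes to the first integral on the right side of (\ref{weak}).

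For the last integral in (\ref{weak}) we use (\ref{mass}) and
\[
\lambda\e\int_\Omega\chi_j\,\partial_ju\,\phi=\lambda\e\int_\Omega(\chi_j-\dv h_j)\,\partial_ju\,\phi-\lambda\e^2\int_\Omega h_j\cdot\nabla(\phi\,\partial_ju).
\]
By (\ref{l0}), this is bounded by $\|\phi\|_\lambda$ times a random variable whose second moment is at most $(C\theta^2+C_\theta\e^2\lambda)\cE(u)$.
The lemma follows by taking $\phi=v-w$.
\end{proof}

\begin{lemma}\label{energy}
We have $|\E\,Q(v)-\langle(-\Delta-\lambda)u,u\rangle-P_\e(u)|\le C\theta\,G(u)$.
\end{lemma}

\begin{proof}
In this proof $\approx$ denotes equality up to $o(1)G(u)$. By (\ref{gradV}) and (\ref{l0}),
\begin{align*}
\E\int_\Omega A\nabla V\cdot\nabla V\approx{}&\|\nabla u\|^2+2\e\,\E[q_l\cdot H_{ij}]\int_\Omega\partial_lu\,\partial_{ij}u\\
&+\e^2\E[AH_{ij}\cdot H_{lm}]\int_\Omega\partial_{ij}u\,\partial_{lm}u+2\e^2\E[\psi_{ij}\,q_m\cdot e_l]\int_\Omega\partial_mu\,\partial_{ijl}u .
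\end{align*}
Since $2\partial_lu\,\partial_{ij}u=\partial_i(\partial_lu\,\partial_ju)+\partial_j(\partial_lu\,\partial_iu)-\partial_l(\partial_iu\,\partial_ju)$, we have
\[
2\int_\Omega\partial_lu\,\partial_{ij}u=\int_{\partial\Omega}n_in_jn_l|\partial_nu|^2 .
\]
As $\E[q_l\cdot\nabla\psi_{ij}]=0$, the term of order $\e$ equals $\e\int_{\partial\Omega}\tau(n)|\partial_nu|^2$.

For the boundary layer, note that
\[
\int_0^\infty\E[q_n\cdot\nabla^n\zeta]\,dt=-\int_0^\infty\partial_t\E[\zeta\,n\cdot q_n]\,dt=-\tau(n).
\]
Hence (\ref{inlayer}), (\ref{coarea}) and (\ref{half1}) give
\[
\E\int_\Omega\big\{2A\nabla V\cdot\nabla W+A\nabla W\cdot\nabla W\big\}\approx\e\int_{\partial\Omega}\{\beta(n)-2\tau(n)+O(\theta)\}|\partial_nu|^2 .
\]

For the zero order term, we have $\E(V-u)=0$, and $\lambda\,\E|\langle u,W\rangle|\le C_\theta\e^2\lambda\,\cE(u)$ by (\ref{l2}). So (\ref{mass}) gives
\[
\lambda\,\E\|v\|^2-\lambda\|u\|^2\approx-\e^2\E[\chi_i\chi_j]\int_\Omega\lambda u\,\partial_{ij}u\approx\e^2\E[\chi_i\chi_j]\int_\Omega\Delta u\,\partial_{ij}u .
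\]
In the last step we used $\e^2\|\Delta u+\lambda u\|^2=o(1)G_0(u)$.

The boundary terms add up to $\e\int_{\partial\Omega}\{b(n)+O(\theta)\}|\partial_nu|^2$.
By (\ref{l3}), the terms of order $\e^2$ in $\E\,Q(v)$ add up to $\e^2\int_\Omega K_{ijlm}\partial_{ij}u\,\partial_{lm}u+o(1)G(u)$, where $K$ is totally symmetric.
Comparison with (\ref{defF}) shows that $K_{ijlm}\xi_i\xi_j\xi_l\xi_m=\mathcal F_\xi(\psi_{ij}\xi_i\xi_j)$. We conclude by (\ref{bulk2}) and (\ref{c3}).
\end{proof}

\noindent{\it Proof of Theorem \ref{mean}.}
The bound for $\lambda\,\E\|w-u\|^2$ follows from Lemma \ref{approx}, (\ref{mass}), (\ref{l0}) and (\ref{c3}).
Since $(\cL_\e+\lambda)w=f$, for every $\phi\in H_0^1(\Omega)$ we have
\begin{equation}\label{Qw}
Q(w,\phi)=\langle(-\Delta-\lambda)u,\phi\rangle-2\lambda\langle w-u,\phi\rangle .
\end{equation}
Therefore $|Q(w,\phi)|\le\{G_0(u)^{1/2}+2\sqrt\lambda\,\|w-u\|\}\|\phi\|_\lambda$. Take $\phi=w-v$.
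Then $Q(w)-Q(v)=2Q(w,\phi)-Q(\phi)$, and Lemma \ref{approx} gives $\E|Q(w)-Q(v)|\le C\theta G(u)$. Now apply Lemma \ref{energy}.\qed

\section{The resolvent, part II: fluctuations}

Define two random quadratic forms on $\cV$ by
\[
J_1(u)=\langle Tf,f\rangle,\qquad J_2(u)=\lambda\|Tf\|^2 .
\]

\begin{thm}\label{conc}
With overwhelming probability, uniformly in the choice of $k$ and $\lambda$,
\[
|J_i(u)-\E J_i(u)|\le\ell^{-1}G(u)\qquad\text{for all }u\in\cV\text{ and }i=1,2 .
\]
\end{thm}

Let $U_z=\Omega\cap B(\e z,\e r_0)$. By (\ref{local}), changing $Z_z$ changes $A(x/\e)$ in $\Omega$ only on $U_z$.
The sets $U_z$ have bounded overlap, and at most $C\e^{-d}$ of them are nonempty.

\begin{lemma}\label{localenergy}
Let $r=\e\ell^3$. Outside an event of probability at most $Ce^{-c\ell^3}$,
\[
\int_{U_z}|\nabla Tg|^2\le Cr^d\lambda^{-1}\|g\|^2_{L^\infty}\qquad\text{for all $z$ and all }g\in L^\infty(\Omega).
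\]
\end{lemma}

\begin{proof}
Choose $x\in U_z$, so that $U_z\subset\Omega(x,r)$. Put $r_j=2^jr$, and choose $m$ so that $R=r_m\in[\frac1{2\omega},\frac1\omega]$.
We exclude the events in Theorem \ref{lip} for the pairs of radii $(r,r_j)$, $j\le m$, and for all $z$.

Assume $\|g\|_{L^\infty}=1$. By the maximum principle $|Tg|\le\lambda^{-1}$. So $F=\cL_\e Tg$ satisfies $|F|\le2$.
Let $F_0$ be the restriction of $F$ to $\Omega(x,r)$. For $1\le j\le m$, let $F_j$ be its restriction to $\Omega(x,r_j)\setminus\Omega(x,r_{j-1})$.
Let $v_j\in H^1_0(\Omega(x,R))$ solve $\cL_\e v_j=F_j$. The Sobolev inequality gives $\int|\nabla v_j|^2\le Cr_j^{d+2}$.
Since $\cL_\e v_j=0$ in $\Omega(x,r_{j-1})$ for $j\ge1$, Theorem \ref{lip} yields
\[
\|\nabla v_j\|_{L^2(\Omega(x,r))}\le Cr^{d/2}r_j,\qquad0\le j\le m .
\]
The function $Tg-\sum v_j$ solves the homogeneous equation in $\Omega(x,R)$. By Caccioppoli's inequality for $Tg$, its energy there is at most $CR^{d+2}$.
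So it obeys the same bound with $R$ in place of $r_j$. Summation gives $\|\nabla Tg\|_{L^2(U_z)}\le Cr^{d/2}R$.
\end{proof}

\noindent{\it Proof of Theorem \ref{conc}.}
Let $T+K_z$ be the resolvent after $Z_z$ has been resampled. The energy estimate and the resolvent identity give
\[
\|K_zg\|_\lambda\le C\|\nabla Tg\|_{L^2(U_z)},\qquad|\langle K_zg,g'\rangle|\le C\|\nabla Tg\|_{L^2(U_z)}\|\nabla Tg'\|_{L^2(U_z)} .
\]
The change in $T^2$ is $K_zT+TK_z+K_z^2$. Hence resampling changes $J_i(u,u')$ by at most $Cm_z(u)^{1/2}m_z(u')^{1/2}$, where
\[
m_z(u)=\int_{U_z}\big\{|\nabla Tf|^2+\lambda^2|\nabla T^2f|^2\big\}
\]
depends only on the original variables. By the energy estimate again,
\begin{equation}\label{summ}
\sum_zm_z(u)\le C\|u\|_\lambda^2\le C\gamma^{-1}G(u).
\end{equation}

Give $\cV$ the inner product $G$. Let $X$ be the symmetric operator that represents $J_i-\E J_i$, and let
$\kappa=\max_z\sup_{u\ne0}m_z(u)/G(u)$. Then $G((X-X^z)u)\le C\kappa\,m_z(u)$. In view of (\ref{summ}), the matrix $Y$ of Theorem \ref{es} satisfies
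$\|Y\|_{\rm op}\le C\kappa/\gamma$. Since $\kappa\le C/\gamma$, we always have $\|Y\|_{\rm op}\le C\e^{-2}$.

Outside the event of Lemma \ref{localenergy} we may apply that lemma to $g=f$ and to $g=\lambda Tf$, noting that $\|\lambda Tf\|_{L^\infty}\le\|f\|_{L^\infty}$.
Together with (\ref{c4}) and (\ref{gamma}), this gives
\[
\|Y\|_{\rm op}\le C_\theta\,\ell^{3d}\Big\{\frac{\e^d\omega^{d-1}}{\gamma^2}+\frac{\ell\,(\e\omega)^d}{\gamma}\Big\}
\le C_\theta\,\ell^{3d}\big\{\ell^{-N/2}+\ell\,\e\omega\big\}\le C_\theta\,\ell^{-4}.
\]
Here we used $d\ge3$, $\e\omega\le\ell^{-N/2}$ and $N=6d+10$. We now apply Theorem \ref{es} with $p=\lceil\ell\rceil$ and $\nu=\dim\cV\le C_\theta\e^{-d}$. By Markov's inequality,
\[
\mathbb P\big\{\|X\|_{\rm op}>\ell^{-1}\big\}\le C_\theta\,\e^{-d}\big\{(C_\theta/\ell)^p+e^{C\ell^2-c\ell^3}\big\},
\]
which is eventually smaller than any power of $\e$.\qed

\section{Convergence rates for eigenvalues}

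In this section we prove the following theorem and deduce Theorem \ref{main-exp}.

\begin{thm}\label{eig}
Let $\theta>0$ be small. With overwhelming probability,
$|\lambda_{\e,k}-\Lambda_{\e,k}|\le C\theta\gamma\lambda_k$ for all $k$ with $\e^2\lambda_k\le\ell^{-N}$.
\end{thm}

We begin with the deterministic numbers $\Lambda_{\e,k}$.

\begin{lemma}\label{eff}
Let $\e^2\lambda_k\le\ell^{-N}$, and put $t=\e\lambda_k$ and $\Delta_k=\Lambda_{\e,k}-\lambda_k$. Then $|\Delta_k|\le C(t+t^2)$. Furthermore:

{\rm(a)} if $b\ge c$, then $\Delta_k\ge ct-Ct^2$;

{\rm(b)} if $D(\xi)\ge c|\xi|^4$, then $\Delta_k\le Ct-ct^2$;

{\rm(c)} if $b\equiv b_0$ and $D(\xi)=D_0|\xi|^4$, then $|\Delta_k+D_0t^2|\le Ct+o(1)t^2$; if in addition $\Omega=B(0,R)$, then
$|\Delta_k-2b_0t/R+D_0t^2|\le C\theta(t+t^2)$.
\end{lemma}

\begin{proof}
Take $\lambda=\lambda_k$. The functions $s\mapsto s\pm\frac12|s-\lambda_k|$ are increasing. By the minimax principle, an inequality
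$P_\e(u)\le a\|u\|^2+\frac12G_0(u)$ on $\cV$ therefore implies $\Delta_k\le a$. Likewise, $P_\e(u)\ge a\|u\|^2-\frac12G_0(u)$ implies $\Delta_k\ge a$.

Since $|P_\e|\le C\cE$, the first assertion follows from (\ref{c3}). For the others we note that
\begin{equation}\label{lap}
\e^2\|\Delta u\|^2=t^2\|u\|^2+o(1)G_0(u).
\end{equation}
Part (a) follows from (\ref{lap}) and from (\ref{c2}) with a fixed small $\theta$, because $x\cdot n\le C$.

For (b), let $\tilde u=(1-\eta(\delta/\e))u$, which has compact support in $\Omega$. By Plancherel's theorem,
$\int D_{ijlm}\partial_{ij}\tilde u\,\partial_{lm}\tilde u\ge c\|\nabla^2\tilde u\|^2$. By (\ref{l1}) and (\ref{l2}) with $t_0=1$,
\[
\e^2\|\nabla^2(u-\tilde u)\|^2\le C\e\int_{\partial\Omega}|\partial_nu|^2+o(1)\cE(u).
\]
Hence $P_\e(u)\le C\e\int_{\partial\Omega}|\partial_nu|^2-c\e^2\|\Delta u\|^2+o(1)\cE(u)$. We conclude by (\ref{c1}), (\ref{c3}) and (\ref{lap}).

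In case (c), Lemma \ref{layer} shows that $P_\e(u)=b_0\e\int_{\partial\Omega}|\partial_nu|^2-D_0\e^2\|\Delta u\|^2+o(1)\cE(u)$.
We use (\ref{lap}) together with (\ref{c1}), or together with (\ref{c2}) when $x\cdot n\equiv R$.
\end{proof}

\noindent{\it Proof of Theorem \ref{eig}.}
Write $u=u'+u''$, where $u'$ contains the modes with $\lambda_j\le2\lambda_k$, and set
\[
h(u)=\|\nabla u\|^2-\lambda\|u\|^2+P_\e(u').
\]
By Lemma \ref{eff}, $\Lambda_{\e,k}=(1+o(1))\lambda_k$. So the $k$th eigenvalue of $h$ on $\cV$ is $\Lambda_{\e,k}-\lambda$.
Since $\lambda\|u''\|^2\le3G_0(u)$, estimate (\ref{c3}) gives $\cE(u'')=o(1)G(u)$. Hence $P_\e(u)-P_\e(u')=o(1)G(u)$.

We work on the event of Theorem \ref{conc}. With $w=Tf$ and $\hat u=\lambda(-\Delta+\lambda)^{-1}u$, we have $G(\hat u)\le G(u)$ and
\[
Q(w)=J_1(u)-2J_2(u),\qquad\lambda\|w-u\|^2=J_2(u)-2J_1(u,\hat u)+\lambda\|u\|^2 .
\]
Thus Theorems \ref{mean} and \ref{conc} give, for all $u\in\cV$ simultaneously,
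\begin{equation}\label{quenched}
|Q(w)-h(u)|\le C\theta\,G(u),\qquad\lambda\|w-u\|^2\le CG(u).
\end{equation}

The compression of $T$ to $\cV$ is positive definite. Hence every element of $H^1_0(\Omega)$ can be written uniquely as $w+y$, where $w=Tf$ for some $u\in\cV$,
and $y\in H^1_0(\Omega)$ is orthogonal to $\cV$. For such $y$, (\ref{ell}) and (\ref{Qw}) give
\[
Q(y)\ge c\,\theta^{-1}\lambda\|y\|^2,\qquad Q(w,y)=-2\lambda\langle w-u,y\rangle .
\]
Completing the square, we get $Q(w+y)\ge Q(w)-C\theta\lambda\|w-u\|^2$. By (\ref{quenched}), there is $\theta'=C\theta$ such that
\begin{equation}\label{two}
Q(w)\le h(u)+\theta'G(u),\qquad Q(w+y)\ge h(u)-\theta'G(u).
\end{equation}

We absorb the term $\theta'G_0$ by a change of variables. Let
\[
I_\pm\varphi_j=\{1\pm2\theta'\operatorname{sgn}(\lambda_j-\lambda)\}^{1/2}\varphi_j .
\]
By (\ref{c3}), $|P_\e(u')|\le C\gamma\lambda\|u\|^2+o(1)G_0(u)$. The form on the right is diagonal, and $I_\pm-I$ is diagonal with entries $O(\theta)$. Therefore
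\[
h(I_\pm u)=h(u)\pm2\theta'G_0(u)+O(\theta)\big\{\gamma\lambda\|u\|^2+o(1)G_0(u)\big\}.
\]
Together with (\ref{two}), this shows that for $a=C_1\theta\gamma\lambda_k$, with a suitable constant $C_1$,
\[
Q(w)\le h(I_+u)+a\|I_+u\|^2,\qquad Q(w+y)\ge h(I_-u)-a\|I_-u\|^2 .
\]

If $\lambda=\Lambda_{\e,k}+a$, the first inequality shows that $Q\le0$ on a subspace of dimension $k$. So $\lambda_{\e,k}\le\Lambda_{\e,k}+a$.
If $\lambda=\Lambda_{\e,k}-a$, the second shows that $Q\ge0$ on a subspace of $H_0^1(\Omega)$ of codimension $k-1$. So $\lambda_{\e,k}\ge\Lambda_{\e,k}-a$.
Both values of $\lambda$ are deterministic and lie in $[\frac12\lambda_k,\frac32\lambda_k]$.
A union bound over the at most $C\e^{-d}$ values of $k$ completes the proof.\qed

\medskip

\noindent{\it Proof of Theorem \ref{main-exp}.}
With $t=\e\lambda_k$, definition (\ref{gamma}) reads
\begin{equation}\label{gl}
\gamma\lambda_k=t+t^2+\ell^{N/4}(\e\omega)^{(d-3)/2}\,t^{3/2}.
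\end{equation}
If $d\ge4$, the last term is at most $t^{3/2}$, since $\e\omega\le\ell^{-N/2}$. If $d=3$, it is at most $t$ for $t\le\ell^{-N}$, and at most $t^2$ for $t\ge\ell^N$.
Thus $\gamma\lambda_k\le2(t+t^2)$ for nonexceptional $k$, and Theorem \ref{eig} applies.\qed

\section{Frequencies near the microscopic scale}

It remains to consider $\e^2\lambda_k\ge\ell^{-N}$. In this range the eigenvalues are determined by the integrated density of states,
\[
\mathcal N(E)=\E\operatorname{Tr}\big[\mathbf 1_{K}\,\mathbf 1_{[0,E]}(\cL_1)\,\mathbf 1_{K}\big],
\]
where $\cL_1$ acts in $\R^d$ and $K$ is a unit cube. Put $s_k=\e\sqrt{\lambda_k}$. Let $\Phi(s)=0$ for $s\le0$, and
\[
\Phi(s)=\inf\{r\ge0:\ \mathcal N(r^2)\ge c_ds^d\}\qquad\text{for }s>0 .
\]

\begin{lemma}\label{bulkcount}
Let $h=C\e^{1/(4d)}$, with $C$ large. With overwhelming probability,
\[
\Phi(s_k-h)-h\le\e\sqrt{\lambda_{\e,k}}\le\Phi(s_k+h)+h\qquad\text{for all $k$ with }s_k\le1 .
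\]
\end{lemma}

\begin{proof}
Let $L$ be the Dirichlet realization of $\cL_1$ in $\e^{-1}\Omega$, and let $\alpha=\e^{1/4}$.
Fix an even Schwartz function $\rho\ge0$ with integral $1$ and with $\hat\rho$ supported in $[-1,1]$.
For $0\le s\le C$, let $F$ be the convolution of $\alpha^{-2}\rho(\alpha^{-2}\,\cdot)$ with the indicator function of $\{|r|\le s+\alpha/2\}$. Then for $r\ge0$,
\begin{equation}\label{sand}
\mathbf 1_{[0,s]}(r)-C\alpha(1+r)^{-d-1}\le F(r)\le\mathbf 1_{[0,s+\alpha]}(r)+C\alpha(1+r)^{-d-1}.
\end{equation}
Nash's heat kernel bound gives $\operatorname{Tr}[\mathbf 1_K\mathbf 1_{[0,r^2]}(L)\mathbf 1_K]\le Cr^d$ for every unit cube $K$, and the same holds in $\R^d$.
So the variables $X_K=\operatorname{Tr}[\mathbf 1_KF(\sqrt L)\mathbf 1_K]$ are bounded, and the error terms in (\ref{sand}) contribute $O(\alpha)$ per cube.

We use the finite speed of propagation for the wave equation (see \cite{Si}). If $K\subset\e^{-1}\Omega$ is at distance at least $C\alpha^{-2}$ from the boundary,
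then $X_K$ equals the corresponding quantity in $\R^d$, and it depends only on $A$ within distance $C\alpha^{-2}$ of $K$.
The remaining cubes form a fraction $O(\e\alpha^{-2})=O(\alpha)$ of the total. We split the interior cubes into $C\alpha^{-2d}$ families of independent variables and apply Hoeffding's inequality.
The average of the $X_K$ is then within $C\alpha$ of its mean, except with probability $Ce^{-c/\e}$.

Let $n_\e(s)=\e^d|\Omega|^{-1}\#\{j:\e^2\lambda_{\e,j}\le s^2\}$. We apply the above for $s$ in a grid of step $\alpha$. With overwhelming probability, for all $0\le s\le C$,
\[
n_\e(s)\le\mathcal N((s+2\alpha)^2)+C\alpha,\qquad\mathcal N(s^2)\le n_\e(s+2\alpha)+C\alpha .
\]
Weyl's law for $-\Delta$, with Courant's remainder, gives
\begin{equation}\label{weyl}
\e^d|\Omega|^{-1}k=c_ds_k^d+O(\e^{1/2})\qquad\text{for }s_k\le1 .
\end{equation}
Put $r=\e\sqrt{\lambda_{\e,k}}$, which is at most $\mu^{-1/2}$. It follows that $\mathcal N((r+2\alpha)^2)\ge c_ds_k^d-C\alpha$.
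If $r>3\alpha$, it also follows that $\mathcal N((r-3\alpha)^2)\le c_ds_k^d+C\alpha$. Since $h^d$ is a large multiple of $\alpha$, the lemma follows.
\end{proof}

\begin{prop}\label{transfer}
Suppose that, with overwhelming probability,
\begin{equation}\label{hyp}
a_1\le\frac{\lambda_{\e,k}-\lambda_k}{(\e\lambda_k)^2}\le a_2
\end{equation}
for all $k$ with $\e^{1/2}\le\e^2\lambda_k\le\ell^{-N}$. Then for every $\theta>0$ there is $s_0>0$ such that
\begin{equation}\label{Phi}
s^2+(a_1-\theta)s^4\le\Phi(s)^2\le s^2+(a_2+\theta)s^4\qquad\text{for }0<s\le2s_0 .
\end{equation}
Moreover, with overwhelming probability, {\rm(\ref{hyp})} holds with the bounds $a_1-2\theta$ and $a_2+2\theta$ for all $k$ with $\ell^{-N}\le\e^2\lambda_k\le s_0^2$.
\end{prop}

\begin{proof}
Given a small $s$, take $\e=s^{16d}$, so that $h=Cs^4$. By (\ref{weyl}) there are indices with $s_k\in[s+h,s+2h]$ and $s_{k'}\in[s-2h,s-h]$.
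Both lie in the range covered by (\ref{hyp}). With positive probability, (\ref{hyp}) and the conclusion of Lemma \ref{bulkcount} both hold. On this event,
\[
\e\sqrt{\lambda_{\e,k'}}-h\le\Phi(s)\le\e\sqrt{\lambda_{\e,k}}+h .
\]
Hence $s^2+a_1s^4-Cs^5\le\Phi(s)^2\le s^2+a_2s^4+Cs^5$. Since $\Phi$ is deterministic and independent of $\e$, this proves (\ref{Phi}).

Now let $\e\to0$ with $\ell^{-N/2}\le s_k\le s_0$. Then $h=o(s_k^4)$ uniformly in $k$, and the last assertion follows from Lemma \ref{bulkcount} and (\ref{Phi}).
\end{proof}

\noindent{\it Proof of Theorem \ref{main-rate}.}
For $\e^2\lambda_k\le\ell^{-N}$ we combine Theorem \ref{eig}, Lemma \ref{eff} and (\ref{gl}). This also covers the exceptional indices.
In particular, (\ref{hyp}) holds with $a_2=-a_1=C$, and Proposition \ref{transfer} extends (\ref{rate}) to $\e^2\lambda_k\le s_0^2$.
For $\e^2\lambda_k\ge s_0^2$, estimate (\ref{rate}) follows from $\mu\lambda_k\le\lambda_{\e,k}\le\mu^{-1}\lambda_k$.\qed

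\medskip

\noindent{\it Proof of Theorem \ref{main-sign}.}
For $\e^2\lambda_k\le\ell^{-N}$ we use Remark \ref{poisson}, parts (a) and (b) of Lemma \ref{eff}, and Theorem \ref{main-exp} with a small $\theta$. This proves (i).
In case (ii) it also gives (\ref{hyp}) with some $a_2<0$, and Proposition \ref{transfer} covers the remaining indices.\qed

\medskip

\noindent{\it Proof of Corollary \ref{main-cor}.}
For $\e^2\lambda_k\le\ell^{-N}$, both estimates follow from Theorem \ref{main-exp} and Lemma \ref{eff}(c); by (\ref{stat}) the ball may be centered at the origin.
Thus (\ref{hyp}) holds with $a_1$ and $a_2$ arbitrarily close to $-D_0$. Proposition \ref{transfer} then covers the range $\ell^{-N}\le\e^2\lambda_k\le s_0^2$,
in which $\e\lambda_k$ is negligible compared with $(\e\lambda_k)^2$. It also gives $\Phi(s)^2=s^2-D_0s^4+o(s^4)$ as $s\to0$.
Inverting this relation yields (\ref{ids}).\qed

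\begin{thebibliography}{99}

\bibitem{AKM} S. Armstrong, T. Kuusi, and J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity},
Grundlehren Math. Wiss., vol. 352, Springer, 2019.

\bibitem{AS} S. Armstrong and C. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 423--481.

\bibitem{AV} S. Armstrong and R. Venkatraman, \emph{Optimal convergence rates for the spectrum of the graph Laplacian on Poisson point clouds},
arXiv:2312.08149.

\bibitem{BH} A. Barnett and A. Hassell, \emph{Boundary quasi-orthogonality and sharp inclusion bounds for large Dirichlet eigenvalues},
SIAM J. Numer. Anal. \textbf{49} (2011), 1046--1063.

\bibitem{BFJR} P. Bella, J. Fischer, M. Josien, and C. Raithel, \emph{Boundary layer estimates in stochastic homogenization}, arXiv:2403.12911.

\bibitem{BG} A. Benoit and A. Gloria, \emph{Long-time homogenization and asymptotic ballistic transport of classical waves},
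Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 703--759.

\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint, 2025.

\bibitem{CZ} C. Castro and E. Zuazua, \emph{Low frequency asymptotic analysis of a string with rapidly oscillating density},
SIAM J. Appl. Math. \textbf{60} (2000), 1205--1233.

\bibitem{COV} C. Conca, R. Orive, and M. Vanninathan, \emph{On Burnett coefficients in periodic media}, J. Math. Phys. \textbf{47} (2006), 032902.

\bibitem{Du} M. Duerinckx, \emph{Eigenvalue fluctuations for random elliptic operators in homogenization regime}, arXiv:2104.09416.

\bibitem{GO1} A. Gloria and F. Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations},
Ann. Probab. \textbf{39} (2011), 779--856.

\bibitem{GO2} A. Gloria and F. Otto, \emph{The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations},
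arXiv:1510.08290.

\bibitem{HT} A. Hassell and T. Tao, \emph{Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions},
Math. Res. Lett. \textbf{9} (2002), 289--305.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, and O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem{KLS1} C. Kenig, F. Lin, and Z. Shen, \emph{Convergence rates in $L^2$ for elliptic homogenization problems},
Arch. Ration. Mech. Anal. \textbf{203} (2012), 1009--1036.

\bibitem{KLS2} C. Kenig, F. Lin, and Z. Shen, \emph{Estimates of eigenvalues and eigenfunctions in periodic homogenization},
J. Eur. Math. Soc. \textbf{15} (2013), 1901--1925.

\bibitem{MV} S. Moskow and M. Vogelius, \emph{First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof},
Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 1263--1299.

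\bibitem{PMT} D. Paulin, L. Mackey, and J. Tropp, \emph{Efron--Stein inequalities for random matrices}, Ann. Probab. \textbf{44} (2016), 3431--3473.

\bibitem{SSW} W. Schlag, C. Shubin, and T. Wolff, \emph{Frequency concentration and localization lengths for the Anderson model at small disorders},
J. Anal. Math. \textbf{88} (2002), 173--220.

\bibitem{Si} A. Sikora, \emph{Riesz transform, Gaussian bounds and the method of wave equation}, Math. Z. \textbf{247} (2004), 643--662.

\bibitem{So} C. Sogge, \emph{Eigenfunction and Bochner Riesz estimates on manifolds with boundary}, Math. Res. Lett. \textbf{9} (2002), 205--216.

\bibitem{Zhuge} J. Zhuge, \emph{First-order expansions for eigenvalues and eigenfunctions in periodic homogenization}, arXiv:1804.10739.

\end{thebibliography}

\end{document}
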